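# Tree automata present neither the additive group of the rationals nor an infinite field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every tree-automatic abelian group becomes free after finitely many primes are inverted. In particular, $(\mathbb Q,+)$ is not tree-automatic. We also prove that every countable ω-tree-automatic structure is tree-automatic, so $(\mathbb Q,+)$ is not interpretable in the monadic theory S2S of the binary tree. Finally, no infinite field is interpretable in S2S, even with parameters. Presentations are never assumed injective.

## 1. Introduction

A structure is *word-*, *ω-word-*, *tree-* or *ω-tree-automatic* if its elements can be named by finite words, infinite words, finite trees or infinite trees, respectively, so that finite automata recognise equality and the basic relations. The last class contains the other three. It consists of the structures interpretable in S2S, with elements coded by tuples of sets modulo a definable equivalence.

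### Previous results

**Abelian groups.** Tsankov [13] proved that $(\mathbb Q,+)$ and $\mathbb Q/\mathbb Z$ are not word-automatic. Braun and Strüngmann [3] then showed that a torsion-free word-automatic abelian group is an extension of a free group of finite rank by a finite direct sum of Prüfer groups. This approach rests on the small doubling of the set of elements with short names. It does not carry over to trees, where even the free abelian group of countably infinite rank has a presentation. To my knowledge, it was open whether $(\mathbb Q,+)$ is tree-automatic.

**Countable structures.** Kaiser, Rubin and Bárány [7] proved that countable ω-word-automatic structures are word-automatic. For trees, the injective case follows from Niwiński's analysis of countable regular languages [10]. Colcombet and Löding [4, §2] asked whether interpretations in trees by arbitrary sets and by finite sets yield the same countable structures.

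**Rings.** No infinite integral domain is word-automatic [9], ω-word-automatic [1], or finite-word $\alpha$-automatic for $\alpha<\omega_1+\omega^\omega$ (Kartzow [8]). These results leave open whether the real field is interpretable in S2S, a question usually attributed to Rabin.

### New results

**Theorem A.** For every tree-automatic abelian group $G$ there is $N\ge1$ such that $G\otimes\mathbb Z[1/N]$ is a free $\mathbb Z[1/N]$-module.

**Theorem B.** Every countable ω-tree-automatic structure is tree-automatic.

**Corollary.** No countable ω-tree-automatic abelian group contains $\mathbb Q$, or has elements of infinitely many different prime orders. Up to isomorphism, the nonzero ω-tree-automatic subgroups of $\mathbb Q$ are exactly the groups $\mathbb Z[1/n]$.

*Proof.* By Theorems A and B, some $G\otimes\mathbb Z[1/N]$ is free. A copy of $\mathbb Q$, or an element of prime order $p\nmid N$, would survive in this free module, which is impossible. If $0\ne G\le\mathbb Q$, the module has rank one. So $G$ embeds in $\mathbb Z[1/N]$ and is therefore isomorphic to some $\mathbb Z[1/n]$. These groups are word-automatic (see [13]). ∎

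An automaton *with advice* reads one fixed, arbitrary infinite tree alongside its input. This corresponds to allowing set parameters in S2S. Our rings are associative with 1, but need not be commutative.

**Theorem C.** No infinite ring without zero divisors is ω-tree-automatic, even with advice. In particular, the fields $\mathbb R$, $\mathbb C$ and $\mathbb Q_p$ are not interpretable in S2S with parameters.

Theorem B answers the question of [4] for the unlabelled binary tree, with quotients allowed. The Corollary fails with advice, since $(\mathbb Q,+)$ is word-automatic with advice (see [2]). It also fails without countability, since $(\mathbb R,+)$ is ω-word-automatic.

### Method

We share a standard principle with the argument of Kartzow [8], which builds on [5, 9]. An automaton has boundedly many behaviours on a segment of its input, whatever the parameters, and segments with the same behaviour can be exchanged. Kartzow uses this to move names into a small support. He then obtains a contradiction from finite, algebraically generated sets that grow too fast.

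Trees offer too many names for that count, so we count *equations*. The $2^n$ subset sums of $n$ elements satisfy $n2^{n-1}$ addition equations, and these fall into boundedly many classes of behaviour. Exchanging parts of equations within one class gives Lemma 2, which drives Theorems A and C. Theorem B is an infinite-tree counterpart of Kartzow's reduction of supports. Lemma 5 adapts the shuffling argument of [7].

## 2. Preliminaries

Let $T=\{0,1\}^*$, with root $\varepsilon$, and let $T_v=vT$. An *infinite tree* is a labelling of $T$ by a finite alphabet $\Sigma$. A *finite tree* is a labelling of a finite nonempty prefix-closed set in which each node has zero or two children. We write $\sigma(x_0,x_1)$ for the tree with root label $\sigma$ and immediate subtrees $x_0,x_1$. Tuples of trees are read synchronously, with finite trees padded by a blank $\diamond$.

A relation is *regular* if a tree automaton accepts it. On infinite trees we use nondeterministic parity automata: a run is accepting if it starts in an initial state and, on each branch, the largest priority occurring infinitely often is even. We use these standard facts [11, 12].

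- Regular relations on finite words, finite trees or infinite trees are closed under first-order definitions.
- On infinite trees, regular means definable in monadic second-order logic (MSO).
- On finite trees, deterministic bottom-up and nondeterministic top-down automata are equivalent.

A *presentation* of a structure $M$ of finite signature is a surjection $\nu:D\to M$ from a set of trees such that the preimages of equality, of the relations and of the graphs of the operations are regular. Padding turns a presentation by finite trees into one by infinite trees. Presentations by finite trees can always be made injective [4].

For a presentation by infinite trees, let $E$ be the equivalence relation on *all* infinite trees whose classes are the fibres of $\nu$ and the complement of $D$. It is regular.

A *context* $y$ is a tree with the subtree at one node, the *hole*, removed. Inserting $x$ gives the tree $y[x]$. Contexts compose by insertion. Sorting runs by their state at $v$ gives the following.

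**(R)** Fix a parity automaton with $r$ states and a node $v$. For each state $q$ there are a set $X_q$ of tuples of trees and a set $Y_q$ of tuples of contexts with hole $v$, such that $(y_1[x_1],\dots,y_k[x_k])$ is accepted if and only if $(\bar x,\bar y)$ lies in one of the $r$ rectangles $X_q\times Y_q$.

A *block* is a set $T_u\setminus T_v$, where $u$ is a proper ancestor of $v$. The *behaviour* of an input on this block is the set of triples $(q,p,q')$ for which some partial run on the block

- has state $q$ at $u$ and state $q'$ at $v$,
- satisfies the parity condition on every infinite path inside the block, and
- has largest priority $p$ on the path from $u$ to the parent of $v$.

Cutting and joining runs gives two further facts.

**(B1)** There are finitely many behaviours. The behaviours on two consecutive blocks determine the behaviour on their union.

**(B2)** If $\varepsilon=v_0<v_1<\cdots$ lie on a branch, the blocks $B_k=T_{v_k}\setminus T_{v_{k+1}}$ partition $T$. The set of states from which an input is accepted depends only on its sequence of behaviours on these blocks.

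All three facts hold with advice, which is treated as part of the input.

## 3. Counting equations

An *edge* of the $n$-cube is a pair $(I,a)$ with $I\subseteq\{1,\dots,n\}$ and $a\in\{1,\dots,n\}\setminus I$. Its *bottom* is $I$ and its *top* is $I+a:=I\cup\{a\}$. We write $J-a$ for $J\setminus\{a\}$.

**Lemma 1.** If the edges of the $n$-cube are coloured with $r<n/2$ colours, then some colour contains edges
$$(J-i,i),\quad (J-i',i'),\quad (I,j),\quad (I,j')$$
with $i\ne i'$ in $J$ and $j\ne j'$.

*Proof.* Some colour has at least $n2^{n-1}/r>2^n$ edges. Two of them have the same top, and two have the same bottom. ∎

**Lemma 2.** Let $\nu:D\to G$ present an abelian group by infinite trees, possibly with advice. Suppose the automaton for addition has $r$ states, and let $n>2r$. Let $x_1,\dots,x_n$ be trees and $y_1,\dots,y_n$ contexts with a common hole, with all $y_b[x_a]\in D$. Then there are $i\ne i'$ and $j\ne j'$ such that
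$$\nu(y_j[x_i])-\nu(y_{j'}[x_i])=\nu(y_j[x_{i'}])-\nu(y_{j'}[x_{i'}]).$$

*Proof.* For each $I$, choose a name of $\sum_{a\in I}\nu(y_a[x_a])$ and cut it at the common hole as $\eta_I[\xi_I]$. Each edge $(I,a)$ gives an accepted triple
$$\bigl(y_a[x_a],\ \eta_I[\xi_I],\ \eta_{I+a}[\xi_{I+a}]\bigr).$$
Colour the edge by a rectangle from (R) containing this triple, and apply Lemma 1.

For $a\in\{i,i'\}$ and $b\in\{j,j'\}$, insert the subtrees of the edge $(J-a,a)$ into the contexts of the edge $(I,b)$. The resulting triple is accepted, so
$$\nu(y_b[x_a])=\nu(\eta_{I+b}[\xi_J])-\nu(\eta_I[\xi_{J-a}]).$$
The first term on the right depends only on $b$, and the second only on $a$. ∎

By padding, Lemma 2 also applies to finite trees. Note that $n$ does not depend on the hole.

## 4. Proof of Theorem A

In this section trees and contexts are finite, and $\nu:D\to G$ presents an abelian group. We first show that $\nu$ is a positional number system.

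**Proposition 3.** There are a finite set $\Delta$ of digits, a map $t\mapsto\hat t$ with regular graph that relabels each $t\in D$ by digits, and weights $w:T\times\Delta\to G$, such that
$$\nu(t)=\sum_{v\in\operatorname{dom}t}w(v,\hat t(v))\qquad(t\in D).$$

*Proof.* For a context $y$ put $D_y=\{x:y[x]\in D\}$. If $y,y'$ have the same hole and $D_y=D_{y'}$, define
$$\delta_{y,y'}(x)=\nu(y[x])-\nu(y'[x])\qquad(x\in D_y).$$
Let $K_{y,y'}$ be the equivalence relation $\delta_{y,y'}(x)=\delta_{y,y'}(x')$ on $D_y$.

Take deterministic bottom-up automata for $D$ and for the relation $\nu t_1-\nu t_2=\nu t_3-\nu t_4$. The set $D_y$ is determined by the map that $y$ induces on the states of the first automaton. The relation $K_{y,y'}$ is determined by the map that $(y,y',y,y')$ induces on the states of the second. Hence, over all holes together, only finitely many sets $D_y$ and relations $K_{y,y'}$ occur, and all are regular.

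Write $y\sim y'$ if the holes agree, $D_y=D_{y'}$, and $\delta_{y,y'}$ has finite range. This is an equivalence relation.

*Step 1: the number of $\sim$-classes with a given hole is bounded, independently of the hole.*

Suppose not, and take $n$ as in Lemma 2. The pigeonhole principle and the finite Ramsey theorem give pairwise inequivalent $y_1,\dots,y_n$ with a common hole, a common set $D_{y_j}$, and a common relation $K=K_{y_j,y_{j'}}$ for $j<j'$. Then $K$ has infinitely many classes. Pairwise $K$-inequivalent $x_1,\dots,x_n$ now contradict Lemma 2.

*Step 2: exchange rules.*

Choose one deterministic bottom-up automaton whose state $s(x)$ determines membership of $x$ in every $D_y$, including $D$, and in every class of every $K_{y,y'}$ of finite index. This is possible because these are finitely many regular sets. If $y\sim y'$, $s(x)=s(x')$ and $y[x]\in D$, then all four trees below lie in $D$, and
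$$\nu(y[x])-\nu(y[x'])=\nu(y'[x])-\nu(y'[x']).\tag{1}$$

We also need the following rule.

(2) *If $y'$ arises from $y$ by replacing a subtree $z$ not containing the hole by $z'$, where $s(z')=s(z)$, then $y\sim y'$.*

Indeed, $s(y[x])=s(y'[x])$ for all $x$, so $D_y=D_{y'}$. For $x\in D_y$, write $y[x]=c_x[z]$ and $y'[x]=c_x[z']$. By (1), $\delta_{y,y'}(x)$ depends only on the $\sim$-class of $c_x$. By Step 1 it takes finitely many values.

*Step 3: a finite-state invariant that refines $\sim$.*

For each reachable state $s$, fix a tree $z_s$ with that state. The *path word* of a context lists, for each proper ancestor of the hole, its label, the direction towards the hole, and the state of the subtree in the other direction. For a path word $u$, let $y_u$ be the context with path word $u$ whose side subtrees are the trees $z_s$. By (2), every context with path word $u$ is $\sim$-equivalent to $y_u$.

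The relation $y_u\sim y_{u'}$ is a regular relation on words. Indeed, if $u,u'$ have the same directions, it is decided by the state maps induced by $y_u$, $y_{u'}$ and $(y_u,y_{u'},y_u,y_{u'})$. These maps can be computed letter by letter.

For each sequence of directions, order the classes of path words by their lexicographically least members. For each $k$, the set of words lying in a $k$-th class is first-order definable from regular relations, so it is regular. By Step 1, only finitely many $k$ occur. Take one deterministic word automaton whose state determines $k$, and let $p(y)$ be its state after reading the path word of $y$ from the root. Then:

(3) *If $y,y'$ have the same hole and $p(y)=p(y')$, then $y\sim y'$.*

*Step 4: digits and weights.*

Let $t\in D$ and $v\in\operatorname{dom}t$. Write $t=y[x]$ with hole $v$. If $x=\sigma(x_0,x_1)$, put $s_i=s(x_i)$ and $\hat t(v)=(p(y),\sigma,s_0,s_1)$. If $x$ is a leaf labelled $\sigma$, put $\hat t(v)=(p(y),\sigma)$. Correctness of this labelling can be checked locally, so the graph of $t\mapsto\hat t$ is regular. The digit $\hat t(v)$ determines $s=s(x)$.

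Put $f(v)=\nu(t)-\nu(y[z_s])$. At a leaf, (1) and (3) show that $f(v)$ depends only on $v$ and $\hat t(v)$. Call this value $w(v,\hat t(v))$. At an inner node,
$$\begin{aligned}
f(v0)&=\nu(y[\sigma(x_0,x_1)])-\nu(y[\sigma(z_{s_0},x_1)]),\\
f(v1)&=\nu(y[\sigma(z_{s_0},x_1)])-\nu(y[\sigma(z_{s_0},z_{s_1})]),
\end{aligned}$$
where the second line uses (2) and (1). Therefore
$$f(v)-f(v0)-f(v1)=\nu(y[\sigma(z_{s_0},z_{s_1})])-\nu(y[z_s]).$$
By (1) and (3), this too depends only on $v$ and $\hat t(v)$. Call it $w(v,\hat t(v))$.

The sum of the weights telescopes to $f(\varepsilon)=\nu(t)-\nu(z_{s(t)})$. Since $\hat t(\varepsilon)$ determines $s(t)$, we can add $\nu(z_{s(t)})$ to the weight at the root. Unused weights are set to $0$. ∎

The weights may depend on $v$ in a complicated way. We next embed $G$ in a group whose defining relations depend on $v$ only through a finite state.

Call an abelian group $H$ *regularly presented* if it has a presentation by generators and relations of the following form.

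- Each $v\in T$ has a type $\theta(v)$ from a finite set. The type $\theta$ of a node determines the types $\theta0,\theta1$ of its children.
- There are $m$ generators at each node. For $a\in\mathbb Z^m$, we write $a_v$ for the corresponding combination of the generators at $v$.
- Each type has a subgroup $L_\theta\le(\mathbb Z^m)^3$. The relations are $a_v+b_{v0}+c_{v1}=0$ for $(a,b,c)\in L_{\theta(v)}$.

**Lemma 4.** If $H$ is regularly presented, then $H\otimes\mathbb Z[1/N]$ is free over $\mathbb Z[1/N]$ for some $N\ge1$.

*Proof.* For each type that occurs, put
$$W_\theta=\{a\in\mathbb Z^m: a_v=0\text{ in }H\text{ for all }v\text{ of type }\theta\},\qquad A_\theta=\mathbb Z^m/W_\theta.$$
Let $C_\theta$ be the quotient of $A_\theta\oplus A_{\theta0}\oplus A_{\theta1}$ by the image of $L_\theta$. If $(a,b,c)\in L_\theta$, $b\in W_{\theta0}$ and $c\in W_{\theta1}$, then $a\in W_\theta$. Hence the natural map $A_\theta\to C_\theta$ is injective.

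List $T$ in breadth-first order as $v_1,v_2,\dots$, and put $H_0=A_{\theta(\varepsilon)}$. For $k\ge1$ and $\theta=\theta(v_k)$, obtain $H_k$ from $H_{k-1}$ by adjoining copies of $A_{\theta0},A_{\theta1}$ at the children of $v_k$ and imposing the relations at $v_k$. Thus $H_k$ is the pushout of
$$H_{k-1}\longleftarrow A_\theta\longrightarrow C_\theta.$$
The right arrow is injective. So $H_{k-1}\to H_k$ is injective, with cokernel $C_\theta/A_\theta$. The union of the $H_k$ is $H$, because the extra relations from the groups $W_\theta$ already hold in $H$.

Choose $N\ge1$ annihilating the torsion of the finitely many finitely generated groups $H_0$ and $C_\theta/A_\theta$. After tensoring with $\mathbb Z[1/N]$, the first term and all successive quotients of the chain are free. So every step splits, and the union is free. ∎

*Proof of Theorem A.* By Proposition 3, the set
$$\{(\hat t_1,\hat t_2,\hat t_3):\nu t_1+\nu t_2=\nu t_3\}$$
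is regular. Take a top-down automaton for it in which every state accepts some tree. Let $Q_v$ be the set of states occurring at $v$ in accepting runs. Then $Q_{vi}$ consists of the states $q_i$ in transitions $q\to a(q_0,q_1)$ with $q\in Q_v$. So $Q_v$ determines $Q_{v0}$ and $Q_{v1}$.

Let $H$ be the abelian group with generators $[v,d]$ and $\langle v,q\rangle$, for nodes $v$, digits $d$ and states $q$, subject to the relations below. Put $[v,\diamond]=0$. For a letter $a=(d_1,d_2,d_3)$, put $[v,a]=[v,d_1]+[v,d_2]-[v,d_3]$. The relations are:

- $\langle\varepsilon,q\rangle=0$ for $q\in Q_\varepsilon$;
- $\langle v,q\rangle=[v,a]+\langle v0,q_0\rangle+\langle v1,q_1\rangle$ for transitions $q\to a(q_0,q_1)$ with $q\in Q_v$;
- $\langle v,q\rangle=[v,a]$ for leaf transitions $q\to a$ with $q\in Q_v$.

This group is regularly presented: the type of $v$ records $Q_v$ and whether $v$ is the root.

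Put $\varphi(t)=\sum_v[v,\hat t(v)]$. Summing the relations along an accepting run gives $\varphi(t_1)+\varphi(t_2)=\varphi(t_3)$ whenever $\nu t_1+\nu t_2=\nu t_3$. In particular, $\varphi$ vanishes on names of $0$ and is constant on the fibres of $\nu$. So it induces a homomorphism $\varphi:G\to H$.

We construct a left inverse $\psi$. Put $\psi[v,d]=w(v,d)$, and call $\psi[v,a]$ the weight of the letter $a$ at $v$. By Proposition 3, every accepted triple has total weight $0$.

For $q\in Q_v$, fix an accepting run with state $q$ at $v$. Any tree accepted from $q$ can be substituted at $v$ in this run. Hence all such trees have the same total weight when placed at $v$. Define $\psi\langle v,q\rangle$ to be that weight, and put $\psi\langle v,q\rangle=0$ for $q\notin Q_v$. All three kinds of relation are respected. So $\psi:H\to G$ is a homomorphism, and $\psi\varphi=\mathrm{id}$ by Proposition 3.

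Thus $G\otimes\mathbb Z[1/N]$ is a direct summand of the free module given by Lemma 4. Since $\mathbb Z[1/N]$ is a principal ideal domain, it is free. ∎

## 5. Trees that differ only at infinity

From now on trees are infinite. In this section $E$ is any regular equivalence relation on all trees, possibly with advice. Behaviours refer to a fixed automaton for $E$.

Fix a branch $\pi$ and a finite family of trees $(t_a)$. By Ramsey's theorem there is an infinite *homogeneous* set $V\subseteq\pi\setminus\{\varepsilon\}$. This means that each pair $(t_a,t_b)$ has

- the same behaviour $h_{ab}$ on all blocks $T\setminus T_v$ with $v\in V$, and
- the same behaviour $e_{ab}$ on all blocks $T_v\setminus T_{v'}$ with $v<v'$ in $V$.

Call the family *separated at infinity* along $V$ if, in addition:

1. the trees $t_a$ are pairwise inequivalent;
2. $h_{aa}=h$ and $e_{aa}=e$ do not depend on $a$;
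3. the sequence $h_{ab},e,e,\dots$ is accepting for all $a,b$.

Condition 3 says that replacing the part of $t_b$ outside $T_v$ by that of $t_a$, for $v\in V$, preserves the class of $t_b$. All these properties pass to infinite subsets of $V$.

Let $B_0,B_1,\dots$ be the blocks cut out by $\{\varepsilon\}\cup V$. For a function $f$ from $\mathbb N$ to the index set, let $t_f$ be the tree that agrees with $t_{f(k)}$ on $B_k$ for every $k$.

**Lemma 5.** Suppose the family is separated at infinity. Let $a\ne b$, and let $S\subseteq\mathbb N$ be infinite with infinite complement. If $f=a$ and $g=b$ on $S$, and $f=g$ outside $S$, then $t_f$ and $t_g$ are inequivalent.

*Proof.* Fix $a,b$. For an arbitrary $S\subseteq\mathbb N$, condition 2 shows that the behaviour sequence of such a pair $(t_f,t_g)$ depends only on $S$. Call $S$ *null* if this sequence is accepting. Then $\{0\}$ is null and $\mathbb N$ is not.

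If $S,S'$ are disjoint and two of $S,S',S\cup S'$ are null, then so is the third. To see this, start from $t_a$, switch to $t_b$ on the blocks in $S$, then also on those in $S'$, and use that $E$ is an equivalence relation.

Suppose an infinite set $S$ with infinite complement is null. By the preceding paragraph we may assume $0\notin S$. Take $f$ constantly $a$. Merge the blocks in each maximal interval of $S$, and in each maximal interval of its complement. By homogeneity, the behaviour sequence of $(t_f,t_g)$ becomes
$$h,\ e_{ab},\ e,\ e_{ab},\ e,\dots$$
This does not depend on $S$. Hence the set of odd numbers and the set of positive even numbers are both null. Together with $\{0\}$ they make $\mathbb N$ null, a contradiction. ∎

## 6. Proof of Theorem B

Take a presentation of a countable structure, without advice. Then $E$ has countably many classes.

**Kernels.** The *kernel* of a context $y$ is the relation
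$$\ker y=\{(x,x'):y[x]\mathrel E y[x']\}.$$
In the notation of (R) for the automaton of $E$, let $Q(y)=\{q:(y,y)\in Y_q\}$. Then $\ker y$ consists of the pairs accepted from some state in $Q(y)$. So there are only finitely many kernels, and each is a regular equivalence relation with countably many classes.

Their intersection $\approx$ is therefore also regular, with countably many classes. It refines $E$, and $x\approx x'$ implies $y[x]\approx y[x']$ for every context $y$. For the rest of this section, define $\ker y$ and $Q(y)$ using $\approx$ in place of $E$. The finiteness and countability statements remain true.

For a kernel $K$, a tree $t$ and a branch $\pi$, let $I_K(t,\pi)$ be the set of $K$-classes that contain, for every $v\in\pi$, a tree agreeing with $t$ outside $T_v$. The class of $t$ belongs to this set.

**Lemma 6.** The sizes of the sets $I_K(t,\pi)$ have a common finite bound.

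*Proof.* Fix one of the finitely many kernels $K$, and let $\beta$ be the number of behaviours of an automaton for it. Suppose $t_1,\dots,t_M$ represent distinct members of $I_K(t,\pi)$, with $M>\beta^3$. Put $t_0=t$, and take $V\subseteq\pi$ homogeneous for $t_0,\dots,t_M$ with respect to $K$. There are distinct $a,b\ge1$ with
$$(h_{aa},e_{aa},h_{0a})=(h_{bb},e_{bb},h_{0b}).$$

Let $v\in V$. Some tree $t'$ agreeing with $t_0$ outside $T_v$ is $K$-equivalent to $t_b$. Since $h_{0a}=h_{0b}$, the tree $t'$ is also equivalent to the tree consisting of $t_a$ outside $T_v$ and $t_b$ inside. The same holds with $a,b$ exchanged. Hence the family $t_a,t_b$ is separated at infinity.

Enumerate $\mathbb Q$ as $(q_k)_{k\in\mathbb N}$. For each real $\lambda$, form the tree that agrees with $t_a$ on $B_k$ if $q_k<\lambda$, and with $t_b$ on the other blocks. By Lemma 5 these trees are pairwise $K$-inequivalent. This contradicts countability. ∎

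For each kernel $K$ and each $k$ up to the bound, the property $|I_K(t,\pi)|\ge k$ of $(t,\pi)$ is MSO-definable. Fix automata for these finitely many properties.

Define the *type* of a context $y$ whose hole is not the root. It consists of the behaviour of $(y,y)$ for the automaton of $\approx$, together with the behaviours, for the automata just fixed, of $y$ with the path to its hole marked. By (B1), the types form a finite semigroup. The type of $y$ determines $\ker y$.

Let $e$ be an idempotent type. Let $U_e$ be the set of contexts of type $e$, and $K_e$ their common kernel. For $\xi=(u_1,u_2,\dots)\in U_e^\omega$, let $t_\xi$ be the infinite composition $u_1u_2\cdots$, and let $\pi_\xi$ be the branch through the holes.

**Lemma 7.** The trees $t_\xi$, for $\xi\in U_e^\omega$, lie in finitely many $K_e$-classes.

*Proof.* Let $Z$ be the countable set of $K_e$-classes. For $u\in U_e$ we have $\ker(uu)=\ker u=K_e$. So $u[x]$ and $u[x']$ are $K_e$-equivalent if and only if $x$ and $x'$ are. Thus $u$ induces an *injective* map $Z\to Z$. Put
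$$I(\xi)=I_{K_e}(t_\xi,\pi_\xi)=\bigcap_n u_1\cdots u_n(Z).$$
By injectivity, $I(u\xi)=u(I(\xi))$. By Lemma 6, (B2) and the definition of types, all the sets $I(\xi)$ have the same finite size $k$.

Give $U_e$ the discrete topology, so that $U_e^\omega$ is completely metrisable. For each $k$-element set $I\subseteq Z$, the set
$$\{\xi:I(\xi)=I\}=\{\xi: I\subseteq u_1\cdots u_n(Z)\text{ for all }n\}$$
is closed. These countably many sets cover $U_e^\omega$. By the Baire category theorem, one of them contains all sequences beginning with some fixed $u_1,\dots,u_n$.

Then $u_1\cdots u_n(I(\xi))=I$ for every $\xi$. By injectivity, $I(\xi)$ does not depend on $\xi$. This one finite set contains the class of every $t_\xi$. ∎

For each idempotent type $e$, choose a finite set $F_e$ of trees of the form $t_\xi$ representing these classes. Let $F_0=\bigcup_eF_e$.

For a finite set $F$ of infinite trees, an *$F$-term* is a finite tree with inner labels in $\Sigma$ and leaf labels in $F$. It denotes an infinite tree by substitution.

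**Every tree $t$ is $\approx$-equivalent to an $F_0$-term.** Let $\pi$ be a branch. By Ramsey's theorem we can write $t=yu[t_\xi]$, where $u\in U_e$ and $\xi\in U_e^\omega$ for some idempotent $e$, and the hole $v$ of $yu$ lies on $\pi$. Choose $f\in F_e$ with $(t_\xi,f)\in K_e=\ker u$. Then:

- replacing the subtree $t_\xi$ at $v$ by $f$ preserves the $\approx$-class of $t$;
- by (B2), the automaton of $\approx$ accepts $(f,f)$ and $(t_\xi,t_\xi)$ from the same states.

Call a node *replaceable* if its subtree has a replacement in $F_0$ with these two properties. Every branch contains a replaceable node. By König's lemma, the minimal replaceable nodes form a finite antichain meeting every branch.

Perform the replacements at these nodes one at a time. By the second property, earlier replacements do not change the set $Q(\cdot)$ of the context at a later node, so they do not change its kernel. Every step therefore preserves the $\approx$-class. The result is denoted by an $F_0$-term.

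**The presentation by finite trees.** For each $f\in F_0$, choose $F_0$-terms equivalent to its two immediate subtrees. Enlarge $F_0$ to a finite set $F$ by adding the trees denoted by all subterms of these terms. Every $f\in F$ then satisfies an equation
$$f\approx\sigma(f_0,f_1)\qquad\text{with }f_0,f_1\in F.$$
Fix one such equation for each $f$.

Use as names the $F$-terms that denote trees in $D$. Every element has a name. It remains to see that the domain, equality and each basic relation are regular on terms.

Given a tuple of terms, a top-down automaton simulates the original parity automaton. When one component has reached a leaf while others continue, the automaton unfolds that component by the fixed equations, keeping the current member of $F$ in its state. At a leaf of the padded tuple, all components are members of $F$. A finite table then says whether the parity automaton accepts this tuple from the current state. Unfolding preserves $\approx$-classes, so this automaton recognises the required relation. ∎

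## 7. Proof of Theorem C

Suppose $\nu:D\to R$ presents an infinite ring without zero divisors, with advice. In this section kernels are taken with respect to $E$. Call a node $v$ *large* if some context with hole $v$ has a kernel with infinitely many classes.

**Step 1: there is a branch $\pi$ of large nodes.**

The root is large. Suppose neither child of $v$ is large. By (R), only finitely many kernels occur at each child $vi$, so their intersection $\approx_i$ has finitely many classes. For a context $y$ with hole $v$, the $E$-class of $y[\sigma(x_0,x_1)]$ depends only on $\sigma$ and the $\approx_i$-classes of the $x_i$. So $v$ is not large. Thus every large node has a large child.

**Step 2: there is $m$ such that, for every large $v$ and every tree $x_0$, the trees $y[x_0]$ with hole $v$ meet at most $m$ classes of $E$.**

Take $n$ as in Lemma 2. Let the automaton for multiplication have $r$ states, with rectangles $X_q\times Y_q$ at $v$. Put $m=n2^r$.

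If the claim fails, there are $m$ distinct elements $b_j=\nu(y_j[x_0])$. Since $v$ is large, there are also a context $y_0$ with hole $v$ and $m$ distinct elements $a_i=\nu(y_0[x_i])$. For $1\le i,j\le m$, put
$$P_i=\{q:\exists x\ (x_i,x_0,x)\in X_q\},\qquad P'_j=\{q:\exists y\ (y_0,y_j,y)\in Y_q\}.$$
Since $a_ib_j$ has a name, $P_i\cap P'_j\ne\emptyset$.

Keep $n$ indices $i$ with the same $P_i$ and $n$ indices $j$ with the same $P'_j$. Choose $q$ in the intersection, and corresponding witnesses $x'_i$ and $y'_j$. Then $\nu(y'_j[x'_i])=a_ib_j$ for all remaining $i,j$. Lemma 2 gives $i\ne i'$ and $j\ne j'$ with
$$(a_i-a_{i'})(b_j-b_{j'})=0,$$
a contradiction.

**Step 3: for every $\ell$, there are $\ell$ names of commuting nonzero elements that are separated at infinity along some $V\subseteq\pi$.**

First, $R$ has an infinite commutative subring. This is clear if some element has infinitely many powers. Otherwise, cancellation shows that every $c\in R$ satisfies $c^k=c$ for some $k>1$. Jacobson's theorem [6] states that such a ring is commutative.

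Let $\beta$ be the number of behaviours of the automaton for $E$. Choose names $t_a$ of $\beta^2m\ell$ distinct commuting nonzero elements, and a homogeneous set $V\subseteq\pi$. Keep $m\ell$ names with the same pair $(h_{aa},e_{aa})=(h,e)$.

Fix one remaining index $c$ and a node $v\in V$. Consider the trees consisting of $t_a$ outside $T_v$ and $t_c$ inside. By Step 2, for some $\ell$ indices $a$ these trees are all equivalent. For any two such indices $a,b$, the sequence $h_{ab},e,e,\dots$ is therefore accepting. These $\ell$ names are separated at infinity.

**Step 4: the contradiction.**

Take automata for addition and for multiplication of nonzero elements, with $r_+$ and $r_\times$ states. The latter relation is regular because it is first-order definable in $R$. Apply Step 3 with $\ell>2r_+r_\times$, obtaining $t_1,\dots,t_\ell$ and $V$.

For $I\subseteq\{1,\dots,\ell\}$, choose a name $s_I$ of $\sum_{a\in I}\nu(t_a)$ and a name $p_I$ of $\prod_{a\in I}\nu(t_a)$. For each edge $(I,a)$ of the $\ell$-cube, fix accepting runs of the two automata on
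$$(t_a,s_I,s_{I+a})\qquad\text{and}\qquad(t_a,p_I,p_{I+a}).$$

There are finitely many runs. So we can pass to an infinite subset of $V$ such that, for each run:

- its state is constant on $V$;
- for every $k\ge1$, its largest priority on $\pi\cap B_k$ equals the largest priority it takes infinitely often on $\pi$, which is even.

Write $t\star t'$ for the tree that agrees with $t$ on the even-numbered blocks and with $t'$ on the odd-numbered blocks. If two of our runs belong to the same automaton and have the same state on $V$, they can be combined in the same way. The combined run is accepting. Indeed, a branch other than $\pi$ eventually stays in one block, and on $\pi$ every block after the first has even largest priority.

Colour each edge by the pair of states that its two runs take on $V$. Lemma 1 supplies $I,J,i,i',j,j'$. For $a\in\{i,i'\}$ and $b\in\{j,j'\}$, combine the runs of $(J-a,a)$ with those of $(I,b)$. All trees in the resulting accepted triples lie in $D$. With $z_{ab}=\nu(t_a\star t_b)$, we obtain
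$$z_{ab}+\nu(s_{J-a}\star s_I)=\nu(s_J\star s_{I+b}),\tag{4}$$
$$z_{ab}\,\mu_a=\nu(p_J\star p_{I+b}),\qquad\text{where }\mu_a=\nu(p_{J-a}\star p_I)\ne0.\tag{5}$$

Lemma 5, applied to the odd and to the even numbers, gives $z_{ij}\ne z_{ij'}$ and $z_{ij}\ne z_{i'j}$. By (4),
$$\delta:=z_{ij}-z_{ij'}=z_{i'j}-z_{i'j'}\ne0.$$
By (5), $\delta\mu_i=\delta\mu_{i'}$, so $\mu_i=\mu_{i'}$. Applying (5) once more gives $(z_{ij}-z_{i'j})\mu_i=0$. Both factors are nonzero, a contradiction. ∎
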